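\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cp}{cap}
\newtheorem{theorem}{Theorem}
\newtheorem{problem}{Problem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp stability of the second eigenvalue]{Sharp stability of the second Dirichlet eigenvalue via the capacity of overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the sharp quantitative form of the Hong--Krahn--Szeg\H{o} inequality, which answers a question of Brasco and De Philippis. For $n\geq 3$, the deficit in the second Dirichlet eigenvalue of an open subset of $\R^n$ controls the power $(n+2)/2$ of its distance to a pair of disjoint balls. In the plane the sharp bound is quadratic with a logarithmic loss. We also show that every other eigenvalue is stable with the optimal exponent $1/2$.

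Both results rest on a strong form of the Faber--Krahn inequality. A set with deficit $\delta$ agrees, up to measure $C\delta$, with a radial graph whose $H^{1/2}$ norm is at most $C\sqrt\delta$.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the following question: if the second Dirichlet eigenvalue of a set is almost as small as its volume allows, how close is the set to a pair of disjoint balls?

Let $n\geq2$ and let $B\subset\R^n$ be the unit ball. Put $\omega=|B|$ and $\Lambda=\lambda_1(B)$, and write $\Theta$ for any union of two disjoint unit balls. The Hong--Krahn--Szeg\H{o} inequality (see \cite{He06}) says that every open set $\Omega$ with $|\Omega|=2\omega$ satisfies $\lambda_2(\Omega)\geq\lambda_2(\Theta)=\Lambda$. Define the deficit and the asymmetry of such a set by
\[
\delta(\Omega):=\lambda_2(\Omega)-\Lambda,\qquad \A(\Omega):=\inf_\Theta\frac{|\Omega\,\Delta\,\Theta|}{|\Omega|}.
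\]
Brasco and Pratelli \cite{BP12} proved that $\delta(\Omega)\geq c\,\A(\Omega)^{2(n+1)}$. Combined with the sharp Faber--Krahn inequality of Brasco, De Philippis and Velichkov \cite{BDV15}, their argument gives
\begin{equation}\label{e:old}
\delta(\Omega)\geq c\,\A(\Omega)^{n+1};
\end{equation}
see \cite{BD17}. This is the best estimate known to us. An example in \cite{BP12} rules out all exponents below $(n+1)/2$. Brasco and De Philippis posed the remaining question in their survey \cite{BD17}.

\begin{problem}\label{p:BD}
Is the exponent $n+1$ in \eqref{e:old} optimal? If not, what is the optimal exponent?
\end{problem}

Our main result solves Problem \ref{p:BD} in every dimension. Let
\[
\Psi(t):=\begin{cases} t^{(n+2)/2}, & n\geq3,\\[2pt] t^2/\log(e+1/t), & n=2.\end{cases}
\]

\begin{theorem}\label{t:main}
There is $c=c(n)>0$ such that every open set $\Omega\subset\R^n$ with $|\Omega|=2\omega$ satisfies
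\[
\delta(\Omega)\geq c\,\Psi(\A(\Omega)).
\]
This is sharp: there are such sets $\Omega^j$ with $0<\A(\Omega^j)\to0$ and $\delta(\Omega^j)\leq C\,\Psi(\A(\Omega^j))$.
\end{theorem}

In particular the quadratic estimate fails in every dimension, including $n=2$. The spectrum is more stable than the shape.

\begin{theorem}\label{t:spec}
Let $\Omega\subset\R^n$ be open, with $|\Omega|=2\omega$ and $\delta(\Omega)\leq1$. Then for every $k\geq1$,
\[
|\lambda_k(\Omega)-\lambda_k(\Theta)|\leq C(n,k)\,\delta(\Omega)^{1/2}.
\]
The exponent $1/2$ cannot be increased for $k=3$.
\end{theorem}

Both theorems depend on a result about the first eigenvalue. For $\varphi:\Sp\to[-\frac12,\frac12]$ let
\[
U_\varphi:=\{r\theta:\theta\in\Sp,\ 0\leq r<1+\varphi(\theta)\}.
\]

\begin{theorem}\label{t:FK}
Let $\delta>0$, and let $U\subset\R^n$ be open with $\big||U|-\omega\big|\leq\delta$ and $\lambda_1(U)\leq\Lambda+\delta$. Then there are $p\in\R^n$ and a Lipschitz function $\varphi:\Sp\to[-\frac12,\frac12]$ such that
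\[
|U\,\Delta\,(p+U_\varphi)|+\|\varphi\|_{H^{1/2}(\Sp)}^2\leq C(n)\,\delta.
\]
\end{theorem}

No regularity or connectedness is assumed in any of these statements. Note that the first term in Theorem \ref{t:FK} is not squared.

\subsection{Related literature}
The theorem of \cite{BDV15} bounds the distance in measure from $U$ to a ball by $C\sqrt\delta$. Allen, Kriventsov and Neumayer \cite{AKN23} added the $L^2$ distance between the eigenfunctions. Fleschler, Tolsa and Villa \cite{FTV24} obtained versions involving capacities and Hausdorff contents. For smooth small perturbations of a ball, the second variation is known to control the $H^{1/2}$ norm \cite{DP00,BDV15}. Theorem \ref{t:FK} extends this last fact to all open sets. Its role is similar to that of the strong isoperimetric inequality of Fusco and Julin \cite{FJ14}.

The analogue of Theorem \ref{t:spec} for one ball is due to Bucur, Lamboley, Nahon and Prunier \cite{BLNP}, and we follow them in comparing spectra through torsion. For two balls, de Villeroch\'e \cite{dV25} obtained a smaller exponent depending on $n$. He reached the exponent $1/2$ in the case $\lambda_k(\Omega)\geq\lambda_k(\Theta)$.

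Our approach comes from the work of Casey, Engelstein and Toro \cite{CET26} on a different subject, the regularity of two-sided boundaries. They use quantitative Faber--Krahn to attach a hemisphere to each spherical slice of two disjoint domains. Using \cite{BC06}, they bound the capacity of what a domain misses from its hemisphere by the eigenvalue deficit. They then compare hemispheres on two crossing spheres. If hemispheres attached to opposite domains overlap, every point of the overlap is missed by one of the domains, so the overlap has small capacity. We apply this comparison to the two balls attached to the nodal domains of a second eigenfunction.

\subsection{Strategy of the proof}
The set $\Omega$ contains two disjoint sets $\Omega_1,\Omega_2$, each close to a unit ball. The difficulty is that the two balls need not be disjoint. Suppose that they overlap in a lens of height $h$. Its volume is comparable to $h^{(n+1)/2}$, and bounding this volume by $C\sqrt\delta$ gives \eqref{e:old}. We proceed instead in two steps:
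\begin{enumerate}
\item[(i)] (Graph approximation) prove Theorem \ref{t:FK}, and apply it to $\Omega_1$ and $\Omega_2$;
\item[(ii)] (Overlap) observe that one of the two graphs must retreat by about $h$, on average, over a spherical cap of radius $\sqrt h$. This costs $h^2$ times the capacity of the cap, which is comparable to $\Psi(h)$.
\end{enumerate}
The capacity estimate of \cite{CET26} loses powers and applies away from the edge of the hemisphere. Our lens lies at the edge of both balls, which is why we need (i). To prove (i), we compare the torsion function with a radial function in energy, integrating only over the set itself. We then measure its superlevel sets along rays and apply a Lipschitz truncation. For Theorem \ref{t:spec}, the comparison in (ii) is used again to show that any neck joining the two pieces is narrow.

\subsection{Outline of the article}
Section \ref{s:prelim} contains background, two capacity estimates, and the examples that show sharpness. Section \ref{s:analytic} proves Theorem \ref{t:FK}. Section \ref{s:geometric} treats the overlap and the neck, and ends with the proofs of Theorems \ref{t:main} and \ref{t:spec}.

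\medskip
\noindent{\bf AI Disclosure:} This article was written by an AI system.

\section{Examples and Preliminaries}\label{s:prelim}

Constants, including those in $\lesssim$ and $\approx$, depend only on $n$ unless we say otherwise. Functions in $H^1_0(U)$ are extended by zero.

\subsection{Eigenvalues and torsion}
Let $U$ be open and of finite measure. Its torsion function $w_U\in H_0^1(U)$ solves $-\Delta w_U=1$ in $U$, and $T(U):=\int w_U=\int|\nabla w_U|^2$. The function $w_U$ is positive in $U$ and increases with $U$. It satisfies $\Delta w_U\geq-1$ in $\R^n$ and $\|w_U\|_\infty\lesssim|U|^{2/n}$. We use the following four known inequalities:
\begin{gather}
|U|^{2/n}\lambda_1(U)-\omega^{2/n}\Lambda\gtrsim\inf\big\{|U\Delta B'|^2/|U|^2: B'\text{ a ball},\ |B'|=|U|\big\},\label{e:BDV}\\
T(U)\leq T(B)\,(|U|/\omega)^{(n+2)/n},\label{e:SV}\\
T(U)\,\lambda_1(U)^{(n+2)/2}\geq T(B)\,\Lambda^{(n+2)/2},\label{e:KJ}\\
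\lambda_{k+1}(U)\leq(1+4/n)\,\lambda_k(U).\label{e:PPW}
\end{gather}
The first is the main theorem of \cite{BDV15}. The second and third are the inequalities of Saint-Venant and Kohler-Jobin; see \cite{Br14}. The last is due to Payne, P\'olya and Weinberger; see \cite{He06}.

The next lemma is a form of an estimate of Bucur (see \cite{BLNP}).

\begin{lemma}\label{l:bucur}
If $U\subset U'$ are open sets of finite measure, then
\[
0\leq\frac1{\lambda_k(U')}-\frac1{\lambda_k(U)}\lesssim\lambda_k(U')^{n/2}\,\big(T(U')-T(U)\big).
\]
\end{lemma}

\begin{proof}
Let $R,R'$ be the inverses of the two Dirichlet Laplacians, regarded as operators on $L^2(\R^n)$. Let $f$ be a unit vector in the span of the first $k$ eigenfunctions of $U'$. The heat kernel bound $(4\pi t)^{-n/2}$ at $t=1/\lambda_k(U')$ gives $\|f\|_\infty^2\lesssim\lambda_k(U')^{n/2}$. Since $R'-R$ preserves positivity,
\[
\langle Rf,f\rangle\geq\langle R'f,f\rangle-\|f\|_\infty^2\big(T(U')-T(U)\big).
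\]
Now use $\langle R'f,f\rangle\geq1/\lambda_k(U')$ and the max-min principle for $R$.
\end{proof}

\subsection{Capacity}
We use the norm
\[
\|\varphi\|_{H^{1/2}}^2=\int_{\Sp}\varphi^2+\int_{\Sp}\int_{\Sp}\frac{|\varphi(\theta)-\varphi(\theta')|^2}{|\theta-\theta'|^n}\,d\theta\,d\theta'.
\]
Let $\cp(r):=r^{n-2}$ if $n\geq3$, and $\cp(r):=1/\log(e+1/r)$ if $n=2$. Then
\[
\Psi(h)\approx h^2\cp(\sqrt h)\qquad\text{for }0<h\leq1.
\]

\begin{lemma}\label{l:cap}
If $K\subset\Sp$ is a spherical cap of radius $r\leq1$, then
\[
\int_K|\varphi|\lesssim r^{n-1}\cp(r)^{-1/2}\,\|\varphi\|_{H^{1/2}}.
\]
\end{lemma}

\begin{proof}
For $n\geq3$, use H\"older's inequality and the embedding $H^{1/2}(\Sp)\subset L^{2(n-1)/(n-2)}$. For $n=2$, the $j$th Fourier coefficient of $1_K$ is $O(\min\{r,1/|j|\})$. Hence $\|1_K\|_{H^{-1/2}}^2\lesssim r^2\log(e+1/r)$. Pair $1_K$ with $|\varphi|$, whose norm is at most that of $\varphi$.
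\end{proof}

We also need to know how much torsion is lost when a set is cut along a hyperplane.

\begin{lemma}\label{l:cut}
Let $\Omega$ be open with $|\Omega|=2\omega$, let $P$ be a hyperplane, and let $s=\HH^{n-1}(\Omega\cap P)$. Then $T(\Omega)-T(\Omega\setminus P)\lesssim s^{n/(n-1)}$.
\end{lemma}

\begin{proof}
Assume that $P=\{x_n=0\}$ and $0<s<\infty$. Let $w_0=w_{\Omega\setminus P}$, and fix $M=M(n)$ with $w_0\leq M^2/2$. By the weak maximum principle, $w_0\leq M|x_n|-x_n^2/2$ for $|x_n|\leq M$. Near $\Omega\cap P$ the function $w_0$ is smooth up to $P$ from each side, so its two normal derivatives are bounded by $M$. Therefore $z=w_\Omega-w_0$ satisfies
\[
\Big|\int\nabla z\cdot\nabla\zeta\Big|\leq2M\int_P|\zeta|\qquad\text{for all }\zeta\in C_c^\infty(\Omega).
\]
The function $f=\zeta|_P$ obeys the trace inequality $\int|\xi||\hat f|^2\lesssim\|\nabla\zeta\|_2^2$. Splitting frequencies at $|\xi|=L$ gives
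\[
s^{-1}\|f\|_1^2\leq\|f\|_2^2\lesssim L^{n-1}\|f\|_1^2+L^{-1}\|\nabla\zeta\|_2^2.
\]
Taking $L$ to be a small multiple of $s^{-1/(n-1)}$, we get $\|f\|_1^2\lesssim s^{n/(n-1)}\|\nabla\zeta\|_2^2$. Since $z\in H_0^1(\Omega)$, it follows that $\|\nabla z\|_2^2\lesssim s^{n/(n-1)}$. Finally, $\|\nabla z\|_2^2=T(\Omega)-T(\Omega\setminus P)$.
\end{proof}

\subsection{Examples}
Both examples use the fact that the ball is a critical point for the Faber--Krahn inequality.

\begin{lemma}\label{l:transplant}
Let $\Phi:\R^n\to\R^n$ have a sufficiently small Lipschitz constant, and let $U=(\mathrm{id}+\Phi)(B)$. Then
\[
|U|^{2/n}\lambda_1(U)\leq\omega^{2/n}\Lambda+C\int_B|D\Phi|^2.
\]
\end{lemma}

\begin{proof}
Let $u$ be the normalized first eigenfunction of $B$, and let $J=\det(I+D\Phi)$. Transplanting $u$ to $U$ gives
\[
|U|^{2/n}\lambda_1(U)\leq\Big(\int_BJ\Big)^{2/n}\frac{\int_B|(I+D\Phi)^{-T}\nabla u|^2J}{\int_Bu^2J}
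=\omega^{2/n}\Lambda\,(1+\mathcal L(\Phi))+O\Big(\int_B|D\Phi|^2\Big),
\]
where
\[
\mathcal L(\Phi)=\frac2{n\omega}\int_B\dv\Phi+\frac1\Lambda\int_B\big[(|\nabla u|^2-\Lambda u^2)I-2\nabla u\otimes\nabla u\big]:D\Phi.
\]
The matrix in brackets is divergence free, and $|\nabla u|$ is constant on $\partial B$. So $\mathcal L(\Phi)$ is a constant multiple of $\int_{\partial B}\Phi\cdot x$. The constant is zero, because $\mathcal L(\mathrm{id})=0$.
\end{proof}

\begin{example}[Theorem \ref{t:main} is sharp]\label{ex:main}
Let $h>0$ be small. Choose $\eta:\R^n\to[0,1]$ equal to $1$ on $B(e_n,2\sqrt h)$ as follows. If $n\geq3$, let $\eta$ decrease linearly in $|x-e_n|$ and vanish for $|x-e_n|\geq4\sqrt h$. If $n=2$, let it decrease linearly in $\log|x-e_n|$ and vanish for $|x-e_n|\geq1$. As $h\to0$,
\[
|\nabla\eta|\lesssim h^{-1/2},\qquad\int|\nabla\eta|^2\lesssim\cp(\sqrt h),\qquad\int_{\partial B}\eta\to0.
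\]
Let $\Phi=-h\eta e_n$ and $U=(\mathrm{id}+\Phi)(B)$. Every point of $B$ with $x_n\geq1-h$ is moved down by $h$, so $U\subset\{x_n<1-h\}$. The set $U\Delta B$ is covered by the segments $[x,x+\Phi(x)]$ with $x\in\partial B$, so $|U\Delta B|=o(h)$.

Take the union of $U-(1-h)e_n$ and its reflection in $\{x_n=0\}$. Dilate it by a factor $1+o(h)$ to obtain a set $\Omega$ of measure $2\omega$. The two components are congruent, so Lemma \ref{l:transplant} gives $\delta(\Omega)\lesssim h^2\cp(\sqrt h)\approx\Psi(h)$.

Up to measure $o(h)$, the set $\Omega$ is the union $W$ of the unit balls centered at $p_\pm=\pm(1-h)e_n$. Hence $\A(\Omega)\lesssim h$. Suppose that $\Theta$ has centers $q_\pm$ and $|\Theta\Delta W|\lesssim h$. After relabeling, $q_\pm\to\pm e_n$ as $h\to0$. The part of $\Theta\Delta W$ in $\{|x_n|>1/2\}$ then has measure at least $c(|q_+-p_+|+|q_--p_-|)$. This is at least $2ch$, because $|q_+-q_-|\geq2$. Thus $\A(\Omega)\approx h$.
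\end{example}

\begin{example}[Theorem \ref{t:spec} is sharp]\label{ex:spec}
As in the case of one ball \cite{BLNP}, we use ellipsoids. Let $U$ be the image of $B$ under $\mathrm{diag}(1+\varepsilon,(1+\varepsilon)^{-1},1,\dots,1)$, and let $\Omega$ consist of two disjoint copies of $U$. By Lemma \ref{l:transplant}, $\delta(\Omega)\lesssim\varepsilon^2$.

Let $u$ be the normalized second eigenfunction of $B$ that is odd in $x_1$. Its transplant is odd, hence orthogonal to the first eigenfunction of $U$. Therefore
\[
\lambda_3(\Omega)=\lambda_2(U)\leq\lambda_3(\Theta)-2\varepsilon\int_B\big((\partial_1u)^2-(\partial_2u)^2\big)+O(\varepsilon^2).
\]
Rellich's identity gives $2\int_B(\partial_ju)^2=\int_{\partial B}x_j^2|\nabla u|^2=c\int_{\partial B}x_j^2x_1^2$. So the integral above is positive, and $|\lambda_3(\Omega)-\lambda_3(\Theta)|\gtrsim\varepsilon$.
\end{example}

\section{The Analytic Argument}\label{s:analytic}

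In this section we prove Theorem \ref{t:FK}. We may assume that $\delta$ is small, since otherwise $\varphi=0$ works. By \eqref{e:BDV} and \eqref{e:KJ}, after a translation,
\begin{equation}\label{e:start}
|U\Delta B|\lesssim\sqrt\delta,\qquad T(U)\geq T(B)-C\delta.
\end{equation}
Write $x=r\theta$, and define
\[
V:=\begin{cases}(1-r^2)/(2n),&r\leq1,\\ (1-r)/n,&r\geq1,\end{cases}\qquad b:=-\partial_rV=\frac{\min\{r,1\}}n,\qquad w:=w_U,\qquad\psi:=w-V.
\]
Thus $V^+=w_B$. The function $w_{U\cup B}$ dominates both $w$ and $V^+$. As in \cite{BLNP}, this gives, with \eqref{e:SV} and \eqref{e:start},
\begin{equation}\label{e:L1}
\int_{\R^n}|w-V^+|\leq2T(U\cup B)-T(U)-T(B)\lesssim\sqrt\delta.
\end{equation}

We first bound the energy of $\psi$ on $U$. The starting point is a variant of the classical identity relating torsion to the polar moment of inertia.

\begin{lemma}\label{l:energy}
We have
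\begin{gather}
\int_U|\nabla\psi|^2+\int_B\psi^2+\int_{\R^n\setminus B}w\lesssim\delta,\label{e:energy}\\
|B(0,\tfrac34)\setminus U|+|U\setminus B(0,\tfrac54)|\lesssim\delta.\label{e:far}
\end{gather}
\end{lemma}

\begin{proof}
Consider the finite quantities
\[
E=\int_U|\nabla\psi|^2,\quad Y=\|\psi\|_{L^2(B)},\quad X=\int_{\R^n\setminus B}w,\quad D=\int_{B\setminus U}V,\quad Q=Y^2+Y\sqrt E.
\]

\noindent\textbf{Step 1:} The energy identity. The field $\nabla V$ is bounded and Lipschitz, with $\Delta V=-1$ in $B$ and $\Delta V\leq0$ outside. Hence
\[
E=T(U)+2\int w\,\Delta V+\int_Ub^2\leq-T(U)+2X+\int_Ub^2.
\]
Since $\int_Bb^2=T(B)$, we have $\int_Ub^2=T(B)+n^{-2}(|U|-\omega)+\frac2nD$. By \eqref{e:start},
\begin{equation}\label{e:E}
E\lesssim\delta+X+D.
\end{equation}

\noindent\textbf{Step 2:} The interior. Almost everywhere on $B\setminus U$ we have $\psi=-V$ and $\nabla\psi=x/n$. The divergence theorem for $\psi^2x$ in $B$ therefore gives
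\[
\int_{\partial B}w^2+\frac2n\int_{B\setminus U}r^2V=nY^2+2\int_{B\cap U}\psi\,x\cdot\nabla\psi\lesssim Q.
\]
On $B(0,\frac12)\setminus U$ we have $V\lesssim V^2=\psi^2$. Hence
\begin{equation}\label{e:D}
\int_{\partial B}w^2+D\lesssim Q.
\end{equation}
It follows that $\int_B|\nabla(\psi^2)|\leq2Y\sqrt E+2D\lesssim Q$. The Sobolev inequality in $W^{1,1}(B)$ yields
\[
\|\psi\|_{L^{2n/(n-1)}(B)}^2\lesssim Q\lesssim Y^2+E.
\]
By interpolation and \eqref{e:L1}, $Y^2\leq\varepsilon\|\psi\|^2_{L^{2n/(n-1)}(B)}+C_\varepsilon\delta$ for every $\varepsilon>0$. Absorbing $Y^2$ gives $Y^2\leq\varepsilon E+C_\varepsilon\delta$ for every $\varepsilon>0$. By Young's inequality,
\begin{equation}\label{e:Q}
Q\leq\varepsilon E+C_\varepsilon\delta\qquad\text{for every }\varepsilon>0.
\end{equation}

\noindent\textbf{Step 3:} The exterior. Let $\tau=\delta^{1/(2n+2)}$. Since $\Delta w\geq-1$, the sub-mean value inequality on balls of radius $\tau$ and \eqref{e:L1} give
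\[
w\lesssim\tau+\tau^{-n}\sqrt\delta\lesssim\tau\qquad\text{a.e. in }\R^n\setminus B.
\]
Apply the divergence theorem to $w^2x/r$ outside $B$, where $\partial_rw=\partial_r\psi-1/n$. We obtain
\[
\frac2nX=\int_{\partial B}w^2+\int_{\R^n\setminus B}\Big(\frac{n-1}rw^2+2w\,\partial_r\psi\Big)\lesssim Q+\tau X+\sqrt{\tau XE}.
\]
For small $\delta$ this implies $X\lesssim Q+\tau E$. Together with \eqref{e:E} and \eqref{e:D}, it gives $E\lesssim\delta+Q+\tau E$. Now \eqref{e:Q}, with $\varepsilon$ small, shows that $E\lesssim\delta$. Then also $Q+D+X\lesssim\delta$, which proves \eqref{e:energy}.

The first term in \eqref{e:far} is at most $CD$. For the second, take a radial Lipschitz function $0\leq\eta\leq1$ that vanishes on $B$ and equals $1$ outside $B(0,\frac54)$. Integration by parts gives $|\int\eta\,\partial_rw|\lesssim X$. Hence
\[
\frac1n\int_U\eta=\int_U\eta\,(\partial_r\psi-\partial_rw)\leq\frac1{2n}\int_U\eta+\frac n2E+CX,
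\]
and so $\int_U\eta\lesssim\delta$.
\end{proof}

We next record the displacement of each level set of $w$ along each ray. Fix a Lipschitz function $\chi:(0,\infty)\to[0,1]$ that equals $1$ on $[\frac12,\frac32]$ and vanishes outside $[\frac14,2]$. Let $t_0=V(\frac12)/2$ and $\Cy=\Sp\times(0,t_0)$. Define a bounded function on $\Cy$ by
\[
g(\theta,t):=\int\chi(r)\,b(r)\,\big(1_{\{w(r\theta)>t\}}-1_{\{V(r)>t\}}\big)\,dr.
\]
We prove a $BV$ estimate for $g$ and then truncate. This follows the pattern of the Lipschitz approximation of currents in \cite{DS14}.

\begin{lemma}\label{l:BV}
We have $g\in BV(\Cy)$ and $\|g\|_{L^1}\lesssim\sqrt\delta$. Moreover $Dg=f+\mu$, where $f$ is a vector field and $\mu$ is a vector measure with $\|f\|_{L^2}^2+|\mu|(\Cy)\lesssim\delta$.
\end{lemma}

\begin{proof}
The $L^1$ bound follows from \eqref{e:L1}. Let $\zeta\in C_c^\infty(\Cy)$, extended by zero to all $t\in\R$. Put
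\[
Z(\theta,t)=\int_0^t\zeta(\theta,s)\,ds,\qquad N(\zeta)=\sqrt\delta\,\|\zeta\|_2+\delta\,\|\zeta\|_\infty.
\]
Double integrals below are taken with respect to $dr\,d\theta$ on $\frac14<r<2$. On this shell $dr\,d\theta\approx dx$ and $b\approx1$.

For a.e.\ $\theta$ the function $r\mapsto w(r\theta)$ is absolutely continuous. Since $b=\partial_r\psi-\partial_rw$, integration by parts gives
\begin{equation}\label{e:ray}
\int\chi b\,\zeta(\theta,w)\,dr=\int\chi'\,Z(\theta,w)\,dr+\int\chi\,\zeta(\theta,w)\,\partial_r\psi\,dr.
\end{equation}
Note that $\zeta(\theta,w)=0$ outside $U$. Apply \eqref{e:ray} to $|\zeta|^2$, use $|\partial_r\psi|\leq b/2+C|\nabla\psi|^2$, and integrate in $\theta$. By \eqref{e:energy},
\[
\iint\chi\,|\zeta(\theta,w)|^2\lesssim\|\zeta\|_2^2+\delta\|\zeta\|_\infty^2.
\]
The Cauchy--Schwarz inequality and \eqref{e:energy} then give
\begin{equation}\label{e:N}
\iint\chi\,|\zeta(\theta,w)|\,|\nabla\psi|\lesssim N(\zeta).
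\end{equation}
The same proof applies to vector valued $\zeta$.

Identity \eqref{e:ray} also holds with $V$ in place of $w$ and without the last term. Therefore
\[
\int_\Cy g\,\partial_t\zeta=\iint\chi b\,\big(\zeta(\theta,w)-\zeta(\theta,V)\big)=\iint\chi'\big(Z(\theta,w)-Z(\theta,V)\big)+O(N(\zeta)).
\]
For $r\in[\frac14,\frac12]$ we have $V\geq2t_0$, so $Z(\theta,w)=Z(\theta,V)$ unless $|\psi|\geq t_0$. For $r\in[\frac32,2]$ we have $Z(\theta,V)=0$ and $|Z(\theta,w)|\leq\|\zeta\|_\infty w$. By \eqref{e:energy}, the last double integral is $O(\delta\|\zeta\|_\infty)$.

Now let $\zeta$ be a test vector field tangent to $\Sp$. Integrate by parts on each sphere. The radial function $V$ contributes nothing, and $\nabla_\theta w=\nabla_\theta\psi$. So \eqref{e:N} gives
\[
\int_\Cy g\,\dv_\theta\zeta=-\iint\chi b\,\zeta(\theta,w)\cdot\nabla_\theta\psi=O(N(\zeta)).
\]
Thus $|\int_\Cy g\dv\zeta|\lesssim N(\zeta)$ for every test vector field on $\Cy$. Extend this functional from the diagonal of $L^2\times C_0$ by the Hahn--Banach theorem. The Riesz representation theorems then provide $f$ and $\mu$.
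\end{proof}

\begin{proof}[Proof of Theorem \ref{t:FK}]
\textbf{Step 1:} Lipschitz truncation. Let $M$ be the Hardy--Littlewood maximal operator on $\Cy$, and let $\mathcal B=\{M|Dg|>1\}$. The $L^2$ and weak $L^1$ bounds for $M$ give $|\mathcal B|\lesssim\delta$. At Lebesgue points of $g$, the Poincar\'e inequality gives the standard estimate
\[
|g(y)-g(y')|\lesssim\mathrm{dist}(y,y')\,\big(M|Dg|(y)+M|Dg|(y')\big).
\]
So there is a function $G$ on $\overline\Cy$, with $\|G\|_\infty+\mathrm{Lip}(G)\lesssim1$, that equals $g$ a.e.\ outside $\mathcal B$.

Let $m$ be the density of the absolutely continuous part of $\mu$. Almost everywhere outside $\mathcal B$ we have $\nabla G=f+m$ and $|\nabla G|\leq1$. These imply $|\nabla G|^2\leq|f|^2+2|m|$ there. It follows that
\[
\int_\Cy|\nabla G|^2\lesssim\delta,\qquad\|g-G\|_{BV(\Cy)}\lesssim|\mathcal B|+\int_{\mathcal B}|f|+|\mu|(\Cy)\lesssim\delta.
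\]
Since $\|G\|_{L^1}\lesssim\sqrt\delta$, we also get $\|G\|_{H^1}^2\lesssim\delta$.

As $t\downarrow0$, the functions $g(\cdot,t)$ converge in $L^1(\Sp)$ to
\[
g_0(\theta)=\int\chi b\,(1_U-1_B)(r\theta)\,dr.
\]
Let $\varphi_0=G(\cdot,0)$. The trace theorems in $H^1$ and in $BV$ give
\begin{equation}\label{e:trace}
\|\varphi_0\|_{H^{1/2}}^2+\|g_0-\varphi_0\|_{L^1(\Sp)}\lesssim\delta.
\end{equation}

\noindent\textbf{Step 2:} The set $U$ is nearly star-shaped. For a.e.\ $\theta$, let $\rho(\theta)$ be the first zero in $[\frac14,2]$ of the absolutely continuous function $r\mapsto w(r\theta)$. If there is no zero, put $\rho(\theta)=2$. Let $I_\theta=\{r\in(\rho(\theta),2):r\theta\in U\}$. If $\rho(\theta)<2$, then
\[
0\leq w(2\theta)=\int_{I_\theta}(\partial_r\psi-b)\,dr.
\]
By Cauchy--Schwarz, $|I_\theta|\lesssim\int_{I_\theta}|\nabla\psi|^2\,dr$. Hence $\int|I_\theta|\,d\theta\lesssim\delta$. Together with \eqref{e:far}, this shows that
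\begin{equation}\label{e:star}
\big|U\,\Delta\,\{r\theta:r<\rho(\theta)\}\big|\lesssim\delta.
\end{equation}

\noindent\textbf{Step 3:} Conclusion. By \eqref{e:star} and \eqref{e:far}, we have $\rho(\theta)\in[\frac12,\frac32]$ outside a set of directions of measure $O(\delta)$. When $\rho(\theta)\in[\frac12,\frac32]$,
\[
g_0(\theta)=\int_1^{\rho(\theta)}b\,dr+O(|I_\theta|)=-V(\rho(\theta))+O(|I_\theta|).
\]
Let $F:\R\to[-\frac12,\frac12]$ be the nondecreasing Lipschitz function with $F(-V(r))=r-1$ for $r\in[\frac12,\frac32]$. Put $\varphi=F\circ\varphi_0$. Since $F(0)=0$, \eqref{e:trace} gives $\|\varphi\|_{H^{1/2}}^2\lesssim\delta$ and $\int|\rho-1-\varphi|\,d\theta\lesssim\delta$. The theorem now follows from \eqref{e:star}.
\end{proof}

\section{The Geometric Argument}\label{s:geometric}

We now apply Theorem \ref{t:FK} to two disjoint pieces of $\Omega$ and compare the two graphs where they meet. In the next three lemmas, $|\Omega|=2\omega$ and $\delta(\Omega)\leq\delta$, where $0<\delta\leq\delta_0$ and $\delta_0=\delta_0(n)$ is small. The choice of the pieces is classical; see \cite{BP12}.

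\begin{lemma}\label{l:pieces}
There are disjoint open sets $\Omega_1,\Omega_2\subset\Omega$ with $\lambda_1(\Omega_i)\leq\Lambda+\delta$, points $p_i\in\R^n$, and functions $\varphi_i:\Sp\to[-\frac12,\frac12]$ such that
\[
\big||\Omega_i|-\omega\big|+|\Omega\setminus(\Omega_1\cup\Omega_2)|+|\Omega_i\,\Delta\,(p_i+U_{\varphi_i})|+\|\varphi_i\|_{H^{1/2}}^2\lesssim\delta.
\]
In particular, the balls $B_i=B(p_i,1)$ satisfy $|\Omega_i\Delta B_i|\lesssim\sqrt\delta$.
\end{lemma}

\begin{proof}
Take orthogonal eigenfunctions $u_1\geq0$ and $u_2$ for $\lambda_1(\Omega)$ and $\lambda_2(\Omega)$. If $u_2$ changes sign, let $\Omega_1=\{u_2>0\}$ and $\Omega_2=\{u_2<0\}$. Otherwise let $\Omega_i=\{u_i\neq0\}$; these sets are disjoint by orthogonality. In both cases $\lambda_1(\Omega_i)\leq\lambda_2(\Omega)$.

By Faber--Krahn, $|\Omega_i|\geq\omega-C\delta$. Since $|\Omega|=2\omega$, this bounds the first two terms. Theorem \ref{t:FK}, applied with $C\delta$, bounds the other two.
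\end{proof}

Define $h$ by $|p_1-p_2|=2-2h$. The following lemma is our version of the overlap argument of \cite{CET26}.

\begin{lemma}[Control on the overlap]\label{l:overlap}
If $h>0$, then $\Psi(h)\lesssim\delta$.
\end{lemma}

\begin{proof}
The lens $L=B_1\cap B_2$ has measure comparable to $h^{(n+1)/2}$. Since $\Omega_1$ and $\Omega_2$ are disjoint, there is an index $i$ with $|L\setminus\Omega_i|\geq|L|/2$. In particular $|L|\lesssim\sqrt\delta$, so $h$ is small.

The lens lies in the cone with vertex $p_i$ over a spherical cap $K$ of radius $C\sqrt h$. Inside this cone, $B_i\setminus(p_i+U_{\varphi_i})$ has measure at most $\int_K|\varphi_i|$. By Lemmas \ref{l:pieces} and \ref{l:cap},
\[
h^{(n+1)/2}\lesssim\delta+h^{(n-1)/2}\cp(\sqrt h)^{-1/2}\sqrt\delta.
\]
If the first term on the right is the larger, then $\Psi(h)\leq h^{(n+1)/2}\lesssim\delta$. Otherwise $\Psi(h)\approx h^2\cp(\sqrt h)\lesssim\delta$.
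\end{proof}

The same comparison controls the neck between the two pieces. In the plane we first adjust the radii of the two balls, which removes the logarithm.

\begin{lemma}[Control on the neck]\label{l:neck}
There is a hyperplane $P$ such that $\HH^{n-1}(\Omega\cap P)^{n/(n-1)}\lesssim\sqrt\delta$, and such that the part of $\Omega$ on each side of $P$ has measure at most $\omega+C\sqrt\delta$.
\end{lemma}

\begin{proof}
\textbf{Step 1:} Adjusting the radii. Rotate so that $p_2-p_1$ is a positive multiple of $e_n$. Let $\theta_1=e_n$ and $\theta_2=-e_n$. If $n\geq3$, put $a=\delta^{1/(n+3)}$ and $m_i=0$. If $n=2$, put $a=\delta^{1/4}$, and let $m_i$ be the mean of $\varphi_i$ on $\{|\theta-\theta_i|<a\}$. In the latter case $|m_i|\lesssim(\delta/a)^{1/2}=\delta^{3/8}$. In all dimensions,
\begin{equation}\label{e:a}
\delta\leq a^{n+1},\qquad a^n\leq\sqrt\delta.
\end{equation}
We claim that
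\begin{equation}\label{e:weighted}
\int_{\Sp}\frac{(\varphi_i-m_i)^2}{(a^2+|\theta-\theta_i|^2)^2}\,d\theta\lesssim a^{n-1}.
\end{equation}
For $n\geq3$, the left side is at most $C\delta a^{-4}=Ca^{n-1}$.

For $n=2$, the double integral in the $H^{1/2}$ norm shows that the mean square oscillation of $\varphi_i$ on every arc is $O(\delta)$. Comparing means on successive dyadic arcs, we find that the mean of $(\varphi_i-m_i)^2$ on $\{|\theta-\theta_i|<2^ja\}$ is $O((1+j)^2\delta)$. So the left side of \eqref{e:weighted} is at most
\[
C\sum_{j\geq0}(1+j)^2\,\delta\,(2^ja)^{-3}\lesssim a.
\]

\noindent\textbf{Step 2:} The adjusted balls barely overlap. Let $B_i'=B(p_i,1+m_i)$. Translate so that $p_1$ and $p_2$ lie on the $x_n$-axis, the top of $B_1'$ is at height $H$, and the bottom of $B_2'$ is at height $-H$. Here $H=h+(m_1+m_2)/2$, which may be negative. By Lemma \ref{l:overlap}, $H\leq1/10$ if $\delta_0$ is small. We claim that $H\leq Ca^2$.

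Suppose that $H\geq4a^2$, and write $x=(x',x_n)$. The cylinder $\{|x'|<a/4,\ |x_n|<H/2\}$ is contained in $B_1'\cap B_2'$. For each $i$, it also lies in the cone with vertex $p_i$ over $\{|\theta-\theta_i|\leq a\}$. Each of its points lies outside $\Omega_1$ or outside $\Omega_2$. Hence
\[
a^{n-1}H\lesssim\delta+\sum_{i=1}^2\int_{|\theta-\theta_i|\leq a}|\varphi_i-m_i|\,d\theta\lesssim a^{n+1},
\]
by \eqref{e:a}, \eqref{e:weighted} and Cauchy--Schwarz. This proves the claim.

\smallskip
\noindent\textbf{Step 3:} Choice of $P$. Let $S=\{|x_n|<a^2\}$, and let $x=p_1+r\theta$ belong to $S\cap(p_1+U_{\varphi_1})$. The height of $p_1$ is $H-1-m_1\leq-\frac12$, and $r\leq\frac32$. So $\theta\cdot e_n\geq\frac16$. Using $1-\theta\cdot e_n=\frac12|\theta-\theta_1|^2$, we obtain
\[
-a^2<x_n\leq H-1-m_1+(1+\varphi_1(\theta))\,\theta\cdot e_n\leq Ca^2-\tfrac14|\theta-\theta_1|^2+|\varphi_1(\theta)-m_1|.
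\]
Therefore either $|\theta-\theta_1|\lesssim a$, or
\[
|\varphi_1(\theta)-m_1|\geq\tfrac18\big(a^2+|\theta-\theta_1|^2\big).
\]
By \eqref{e:weighted}, these directions form a set of measure $O(a^{n-1})$. A ray with $\theta\cdot e_n\geq\frac16$ meets $S$ in a segment of length at most $12a^2$. Thus $|S\cap(p_1+U_{\varphi_1})|\lesssim a^{n+1}$, and the same holds for the second piece.

Lemma \ref{l:pieces} and \eqref{e:a} now give $|\Omega\cap S|\lesssim a^{n+1}$. By Fubini's theorem there is a hyperplane $P=\{x_n=t\}$, with $|t|<a^2$, such that $\HH^{n-1}(\Omega\cap P)\lesssim a^{n-1}$. Since $a^n\leq\sqrt\delta$, this is the first assertion.

Finally, up to measure $C\sqrt\delta$, the set $\Omega\cap\{x_n<t\}$ is contained in $B_1\cup(B_2\cap\{x_n<t\})$. The last set is empty or is a cap of height at most $Ca^2+|m_2|$. Its measure is therefore $O(a^{n+1}+|m_2|^{(n+1)/2})=O(\sqrt\delta)$. The other side of $P$ is treated in the same way.
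\end{proof}

We can now prove the two stability theorems. If $\delta(\Omega)=0$, we apply the estimates below for every small $\delta>0$ and let $\delta\to0$.

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $\A(\Omega)\leq2$, we may assume that $\delta=\delta(\Omega)\leq\delta_0$. By Lemma \ref{l:pieces}, $|\Omega\,\Delta\,(B_1\cup B_2)|\lesssim\sqrt\delta$. If $h\leq0$, the two balls are disjoint. If $h>0$, we separate them by translating one of them by $2h$. Hence
\[
\A(\Omega)\lesssim\max\{\sqrt\delta,h\}.
\]
The function $\Psi$ is increasing, $\Psi(2t)\lesssim\Psi(t)$, and $\Psi(\sqrt\delta)\leq\delta$. Lemma \ref{l:overlap} therefore gives $\Psi(\A(\Omega))\lesssim\delta$. Sharpness was shown in Example \ref{ex:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:spec}]
In this proof constants may also depend on $k$. Every set that appears has first eigenvalue at most $\Lambda+1$. By \eqref{e:PPW}, its first $k$ eigenvalues are $O(1)$. In particular we may assume that $\delta=\delta(\Omega)\leq\delta_0$.

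Let $P$ be the hyperplane of Lemma \ref{l:neck}. Apply Lemma \ref{l:cut}, and then \eqref{e:SV} on each side of $P$. This gives
\[
T(\Omega)\leq T(\Omega\setminus P)+C\sqrt\delta\leq2T(B)+C\sqrt\delta.
\]
By \eqref{e:KJ}, $T(\Omega_i)\geq T(B)-C\delta$. So $T(\Omega)-T(\Omega_1\cup\Omega_2)\lesssim\sqrt\delta$, and Lemma \ref{l:bucur} yields
\[
|\lambda_k(\Omega)-\lambda_k(\Omega_1\cup\Omega_2)|\lesssim\sqrt\delta.
\]

By \eqref{e:SV} we also have $T(\Omega_i\cup B_i)\leq T(B)+C\sqrt\delta$. Apply Lemma \ref{l:bucur} to the inclusions of $\Omega_i$ and of $B_i$ in $\Omega_i\cup B_i$. We obtain
\[
|\lambda_j(\Omega_i)-\lambda_j(B)|\lesssim\sqrt\delta\qquad\text{for }j\leq k.
\]
The spectrum of a disjoint union is the union of the spectra, counted with multiplicity. Hence $|\lambda_k(\Omega_1\cup\Omega_2)-\lambda_k(\Theta)|\lesssim\sqrt\delta$, and the estimate follows. Sharpness was shown in Example \ref{ex:spec}.
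\end{proof}

\begin{thebibliography}{BLNP99}

\bibitem[AKN23]{AKN23} M. Allen, D. Kriventsov and R. Neumayer, \emph{Sharp quantitative Faber--Krahn inequalities and the Alt--Caffarelli--Friedman monotonicity formula}, Ars Inven. Anal. (2023).

\bibitem[BC06]{BC06} J. Bertrand and B. Colbois, \emph{Capacit\'e et in\'egalit\'e de Faber--Krahn dans $\R^n$}, J. Funct. Anal. 232 (2006).

\bibitem[Br14]{Br14} L. Brasco, \emph{On torsional rigidity and principal frequencies: an invitation to the Kohler-Jobin rearrangement technique}, ESAIM Control Optim. Calc. Var. 20 (2014).

\bibitem[BD17]{BD17} L. Brasco and G. De Philippis, \emph{Spectral inequalities in quantitative form}, in: Shape Optimization and Spectral Theory (A. Henrot, ed.), De Gruyter, 2017.

\bibitem[BDV15]{BDV15} L. Brasco, G. De Philippis and B. Velichkov, \emph{Faber--Krahn inequalities in sharp quantitative form}, Duke Math. J. 164 (2015).

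\bibitem[BP12]{BP12} L. Brasco and A. Pratelli, \emph{Sharp stability of some spectral inequalities}, Geom. Funct. Anal. 22 (2012).

\bibitem[BLNP]{BLNP} D. Bucur, J. Lamboley, M. Nahon and R. Prunier, \emph{Sharp quantitative stability of the Dirichlet spectrum near the ball}, arXiv preprint, 2023.

\bibitem[CET26]{CET26} E. Casey, M. Engelstein and T. Toro, \emph{Characterizing higher-dimensional H\"older domains via spherical geometric functions}, arXiv:2610.13866.

\bibitem[DP00]{DP00} M. Dambrine and M. Pierre, \emph{About stability of equilibrium shapes}, M2AN Math. Model. Numer. Anal. 34 (2000).

\bibitem[DS14]{DS14} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents I: gradient $L^p$ estimates}, Geom. Funct. Anal. 24 (2014).

\bibitem[dV25]{dV25} A. de Villeroch\'e, \emph{Quantitative stability control of the full spectrum of the Dirichlet Laplacian by the second eigenvalue}, arXiv preprint, 2025.

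\bibitem[FTV24]{FTV24} I. Fleschler, X. Tolsa and M. Villa, \emph{Faber--Krahn inequalities, the Alt--Caffarelli--Friedman formula, and Carleson's $\varepsilon^2$ conjecture in higher dimensions}, arXiv preprint.

\bibitem[FJ14]{FJ14} N. Fusco and V. Julin, \emph{A strong form of the quantitative isoperimetric inequality}, Calc. Var. Partial Differential Equations 50 (2014).

\bibitem[He06]{He06} A. Henrot, \emph{Extremum Problems for Eigenvalues of Elliptic Operators}, Birkh\"auser, 2006.

\end{thebibliography}

\end{document}
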